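\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb{Z}}}
\def\QQ{{\mathbb{Q}}}
\def\CC{{\mathbb{C}}}
\def\PP{{\mathbb{P}}}
\def\OO{{\mathcal{O}}}
\def\NN{{\mathcal{N}}}
\def\cc{{\mathbf{c}}}
\def\Lsp{\Lambda_{\mathrm{spin}}}

\begin{document}
\title[Chern numbers of surfaces in a fivefold]{Surfaces in any projective fivefold realize almost all Chern numbers of slope between 1 and 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a nonsingular complex projective variety of dimension at least $5$. We show that, for some constant $C$, every pair of positive integers $(a,b)$ with $12\mid a+b$ and $b+Cb^{7/8}\le a\le 3b-Cb^{7/8}$ equals $(c_1^2(S),c_2(S))$ for a non-spin surface $S\subset M$ with ample canonical class and $\pi_1(S)\simeq\pi_1(M)$. There is also a spin one whenever Rokhlin's congruence holds. The dimension $5$ and the limiting slopes $1$ and $3$ are optimal. In addition, every slope in $]1,3]$ is approached by such surfaces of degree $O(\sqrt{c_2})$, the smallest possible order.
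\end{abstract}

\maketitle

%---------------------------------------------------------------
\section{Introduction} \label{intro}

The Chern numbers of a nonsingular complex projective surface $S$ form a point $\cc(S)=(c_1^2(S),c_2(S))$ of the lattice
$$\Lambda=\{(a,b)\in\ZZ^2 \,|\, a+b\equiv0 \pmod{12}\},$$
by Noether's formula. If $S$ is spin, Rokhlin's theorem places it in
$$\Lsp=\{(a,b)\in\Lambda \,|\, a-2b\equiv 0\pmod{48}\}.$$
Surfaces of general type also obey the Bogomolov-Miyaoka-Yau inequality $c_1^2\le3c_2$. Geography studies which of the allowed points occur, and how the answer changes when conditions are imposed on $S$; see \cite[VII]{BHPV04}.

The classical condition is topological. Persson \cite{Per81} realized all rational slopes $c_1^2/c_2$ between $1/5$ and $2$ by simply connected surfaces, and Moishezon and Teicher \cite{MT87} were the first to pass slope $2$. Roulleau and Urz\'ua \cite{RU15} then proved that the slopes of spin, and of minimal non-spin, simply connected surfaces of general type are dense in $[2,3]$. For a prescribed projective fundamental group, Troncoso and Urz\'ua \cite{TU23} obtained density in $[1,3]$, and conjectured that the canonical class can be taken ample. Falla Luza \cite{FL26} has recently extended their interval to $[1/2,3]$, with ample canonical class on $[1/2,2]$.

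A stronger condition is to prescribe a variety $M$ containing $S$, with the same fundamental group. The surface then inherits from $M$ properties such as hyperbolicity or ampleness of the cotangent bundle. For curves, J. A. Chen \cite{Che97} showed that every nonsingular projective variety of dimension at least $3$ contains nonsingular curves of all large genera. \textit{Which Chern numbers of surfaces occur inside every variety of large dimension?} Since $M$ may have ample cotangent bundle, only slopes between $1$ and $3$ can be expected. Our main result says that almost all of this sector occurs.

\begin{theorem} \label{A}
Let $M$ be a nonsingular projective variety with $\dim M\ge5$. There is a constant $C$ such that, for every $(a,b)\in\Lsp$ (resp. $(a,b)\in\Lambda$) with $b>0$ and
$$b+C\,b^{7/8}\ \le\ a\ \le\ 3b-C\,b^{7/8},$$
there is a nonsingular spin (resp. non-spin) surface $S\subset M$ with $\cc(S)=(a,b)$, such that $K_S$ is ample and $\pi_1(S)\to\pi_1(M)$ is an isomorphism.
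\end{theorem}

The case $M=\PP^5$ implies the density theorem of \cite{RU15}, and letting $M$ vary gives the conjecture of \cite{TU23}. The statement is false for some fourfolds, and the left exponent $7/8$ cannot be lowered below $2/3$ (Proposition \ref{limits}). We do not claim that $7/8$ is best possible.

An embedded surface also has a degree, and here we obtain the exact order of growth.

\begin{theorem} \label{B}
Let $M$ be as above, with a fixed projective embedding, and let $r\in\,]1,3]$. There is a sequence of nonsingular spin (resp. non-spin) surfaces $S_n\subset M$, with $K_{S_n}$ ample and $\pi_1(S_n)\simeq\pi_1(M)$, such that
$$c_2(S_n)\to\infty,\qquad \frac{c_1^2(S_n)}{c_2(S_n)}\to r,\qquad \deg S_n=O\big(c_2(S_n)^{1/2}\big).$$
No sequence of nonsingular surfaces of general type with limit slope $r$ has degree $o(c_2^{1/2})$. For $r=3$ we can also require $3c_2-c_1^2=O(c_2^{3/4})$.
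\end{theorem}

There are two main ingredients. The first is a family of simply connected surfaces $Y$ with slope tending to $3$, which carry a very ample divisor $L$ such that $L^2$ and $K_Y\cdot L$ are negligible against $c_2(Y)$. Falla Luza \cite{FL26} pointed out the need for such divisors, and asked whether the surfaces of \cite{RU15} have them. We use different surfaces. As in \cite{RU15}, we start from Hirzebruch's elliptic arrangements \cite{Hir84}, add general fibers, and keep the exceptional curves over the $4$-points out of the branch locus. However, we work on a Kummer surface and extract two roots instead of one. The covers are then nonsingular, and they all lie in one fixed fourfold, which provides $L$. We move them into $M$ by taking complete intersections in a product, a device used in \cite{Cat00,TU23}. An extra factor $\PP^1$ plays the role of Sommese's base changes \cite{Som84}.

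The second ingredient removes the divisibilities that $M$ imposes on the Chern numbers of complete intersections. We blow up the product along subvarieties of dimensions $3$ and $4$, which are large enough for the surface to remain embedded in $M$. By a theorem of Koll\'ar and Voisin \cite{KV24}, integral combinations of these subvarieties behave numerically like $\PP^3$, $\PP^1\times\PP^2$ or $\PP^4$ mapped to a point. The effects of the first two on the Chern numbers generate exactly $\Lsp$, and the three together generate $\Lambda$.

Taking for $M$ one of Mohsen's manifolds \cite{Moh22} gives the following.

\begin{corollary} \label{C}
Let $\Pi$ be the fundamental group of a nonsingular projective variety, for instance the trivial group. For some $C$, every pair $(a,b)$ as in Theorem \ref{A} is realized by a spin (resp. non-spin) projective surface with fundamental group $\Pi$ and a K\"ahler metric of negative holomorphic bisectional curvature.
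\end{corollary}

These surfaces have ample cotangent bundle. The question of the slopes of such surfaces was raised by Debarre \cite{Deb05}, and Conduch\'e and Palmieri \cite{CP05} proved density in $[1,2]$.

The paper is organized as follows. In \S\ref{arr} we define the arrangements, and in \S\ref{covers} the polarized surfaces $(Y,L)$. In \S\ref{centers} we find the subvarieties to be blown up. In \S\ref{ci} we construct the surfaces $S\subset M$ and compute their invariants. Theorem \ref{A} is proved in \S\ref{geo}, and the remaining statements in \S\ref{other}.

\subsection*{Conventions}
We work over $\CC$, and varieties are irreducible. A $k$-point of a curve on a surface is an ordinary point of multiplicity $k$. A surface is spin if $w_2=0$, and $\sigma=\frac13(c_1^2-2c_2)$ is its signature. A divisor class and its pull-backs are denoted by the same letter. We write $\sim$ for linear and $\equiv$ for numerical equivalence. The notation $f\asymp g$ means that $f/g$ lies between two positive constants.

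%---------------------------------------------------------------
\section{Elliptic arrangements on a Kummer surface} \label{arr}

Put $\zeta=e^{2\pi i/6}$ and $T=\CC/\ZZ[\zeta]$. Following \cite{Hir84}, consider the homomorphisms $T\times T\to T$ given by
$$\ell_1=z,\qquad \ell_2=w,\qquad \ell_3=z-w,\qquad \ell_4=z-\zeta w.$$
Since $\zeta$ and $1-\zeta$ are units, $(\ell_i,\ell_j)$ is an automorphism of $T\times T$ for $i\ne j$.

Let $X$ be the minimal resolution of $(T\times T)/\pm1$. It is a K3 surface, so it is simply connected, $K_X\sim0$ and $c_2(X)=24$. Each $\ell_i$ induces an elliptic fibration $p_i\colon X\to T/\pm1=\PP^1$. Its singular fibers lie over the $2$-torsion points and have type $I_0^*$. In particular every fiber has a reduced component. Let $F_i$ be the class of a fiber and $F=F_1+F_2+F_3+F_4$. We have $F_i\cdot F_j=2$ for $i\neq j$, and $F^2=24$.

\begin{proposition} \label{arrangement}
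Let $n>0$ be even, let $e=n^2/2$, and let $m>e$. Put $m_1=m_2=m$ and $m_3=m_4=e$. There are pairwise transversal curves $B_1,\dots,B_4$ in $X$, with $B_i$ a union of $m_i$ nonsingular fibers of $p_i$, such that the $2e^2$ points of $B_3\cap B_4$ are $4$-points of $\sum B_i$, and all other singularities of $\sum B_i$ are $2$-points.
\end{proposition}

\begin{proof}
The kernels of the $\ell_i$ contain $1+4\cdot3=13$ of the sixteen $2$-torsion points of $T\times T$. Let $q$ be one of the other three. The set $\{s\in T \,|\, ns=\ell_i(q)\}$ has $n^2$ elements and is stable under $-1$. It contains no $2$-torsion point, because $n$ is even and $\ell_i(q)\ne0$. Its preimage under $\ell_i$ therefore avoids the fixed points of $-1$, and descends to $e$ nonsingular fibers of $p_i$.

Any two of these four preimages meet transversally in the same set $\{x \,|\, nx=q\}$, which has $n^4$ points. So we obtain an arrangement in $X$ whose only singularities are $n^4/2=2e^2$ $4$-points. Now add $m-e$ general fibers of $p_1$ and $m-e$ general fibers of $p_2$, one at a time, each avoiding the singular points already present.
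\end{proof}

%---------------------------------------------------------------
\section{Simply connected root covers} \label{covers}

We keep this notation. The number $e$ is even, and from now on $m$ is even too. Let $\hat X\to X$ be the blow-up of the $2m^2$ points of $B_1\cap B_2$. Write its exceptional divisor as $E+E'$, where $E$ lies over the $4$-points. Thus $E^2=-2e^2$ and $E'^2=-2(m^2-e^2)$. The strict transforms of the $B_i$ satisfy
$$\hat B_i\sim mF_i-E-E'\quad(i=1,2),\qquad \hat B_i\sim eF_i-E\quad(i=3,4).$$
The curves $\hat B_1+\hat B_2$ and $\hat B_3+\hat B_4$ are nonsingular, and they meet transversally at $8e(m-e)$ points.

Using projective bundles of lines, define the fourfold
$$\mathcal P=\PP\big(\OO(F_1)\oplus\OO(F_2)\big)\times_X\PP\big(\OO(F_3)\oplus\OO(F_4)\big),$$
with fiber coordinates $[u_1:u_2]$, $[u_3:u_4]$. Define $\mathcal P'$ in the same way with $m_iF_i$ in place of $F_i$. The map $\psi\colon\mathcal P\to\mathcal P'$, $u_i\mapsto u_i^{m_i}$, is a Galois cover with group $\ZZ/m\times\ZZ/e$.

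Let $s_i$ be an equation of $B_i$. The ratio $[s_1:s_2]$ embeds $\hat X$ in the first factor of $\mathcal P'$. The ratio $[s_3:s_4]$ is regular on $\hat X$, since all points of $B_3\cap B_4$ have been blown up. So $\hat X\subset\mathcal P'$, and the $i$-th coordinate divisor cuts out $\hat B_i$. We set
$$Y=Y_{m,e}:=\psi^{-1}(\hat X),\qquad \rho=\psi|_Y\colon Y\to\hat X.$$
Locally $Y$ is given by $z^m=f$, $w^e=g$, where $f$ and $g$ are equations of $\hat B_1+\hat B_2$ and $\hat B_3+\hat B_4$. Hence $Y$ is nonsingular. It is connected because the inertia groups generate the Galois group. We have $\rho^*\hat B_i=m_iR_i$, where $R_i=Y\cap\{u_i=0\}$.

\begin{proposition} \label{simply}
The surface $Y$ has trivial fundamental group.
\end{proposition}

\begin{proof}
For $i\in\{1,3\}$ put $B^{(i)}=\sum_{j\ge i}B_j$ and $U_i=\hat X\setminus\bigcup_{j\ge i}\hat B_j$. We claim that there is a central element $\gamma_i\in\pi_1(U_i)$ such that all meridians of $\hat B_i$ equal $\gamma_i$, and all meridians of $\hat B_{i+1}$ equal $\gamma_i^{-1}$.

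Choose components $\Gamma\subset B_i$ and $\Gamma'\subset B_{i+1}$ along which the only singularities of $B^{(i)}$ are $2$-points. For $i=1$ take two of the added general fibers; for $i=3$ any components will do. The map $p_i\colon U_i\to\PP^1$ has connected general fiber, and each of its fibers has a reduced component. Over $p_i(B_i)$, such components are provided by the exceptional curves. By Nori's exact sequence \cite[Lemma 1.5(C)]{Nor83}, these two conditions imply that the fundamental group of a general fiber surjects onto $\pi_1(U_i)$.

Over a small disc around $p_i(\Gamma)$, the curve $B^{(i)}-\Gamma$ is a disjoint union of sections. So the part of $U_i$ over the punctured disc is topologically the product of that punctured disc with a general fiber. It follows that a meridian $\gamma_i$ of $\Gamma$ is central. At a $2$-point of $B^{(i)}$ in $B_i\cap B_{i+1}$, the product of the two local meridians is a meridian of the exceptional curve, which is trivial in $\pi_1(U_i)$. Every component of $B_{i+1}$ meets $\Gamma$ at such a point, and every component of $B_i$ meets $\Gamma'$ at such a point. This proves the claim.

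Since $\hat X$ is simply connected, $\pi_1(U_3)$ is normally generated by meridians. Hence it is cyclic, generated by $\gamma_3$. Likewise, the kernel of the surjection $\pi_1(U_1)\to\pi_1(U_3)$ is the central subgroup $\langle\gamma_1\rangle$. So $\pi_1(U_1)$ is abelian, generated by $\gamma_1$ and a meridian $\gamma$ of $\hat B_3$. The monodromy of $\rho$ sends these elements to generators of the two factors of $\ZZ/m\times\ZZ/e$. Thus $\pi_1(\rho^{-1}(U_1))$ is generated by $\gamma_1^m$ and $\gamma^e$. These are meridians of $R_1$ and $R_3$, so they die under the surjection $\pi_1(\rho^{-1}(U_1))\to\pi_1(Y)$.
\end{proof}

Fix a very ample divisor $H_0$ on $X$, and put
$$L=2\big(H_0+(R_1+F_2)+(R_3+F_4)\big)+F.$$

\begin{proposition} \label{invY}
The divisor $L$ is very ample, and $K_Y+L$ is divisible by $2$ in $\operatorname{Pic}(Y)$. Uniformly for $m>e$, we have
\begin{align*}
c_1^2(Y)&=2me\big(m^2+8me-6e^2+O(m)\big), & K_Y\cdot L&=O(m^2e),\\
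c_2(Y)&=2me\big(m^2+4me-4e^2+O(m)\big), & L^2&=O(me).
\end{align*}
There are constants $\alpha_0,\beta_0>0$ such that, for $m=e+2$,
$$\cc(Y)=(6,2)\,m^4+O(m^3),\quad K_Y\cdot L=\alpha_0m^3+O(m^2),\quad L^2=\beta_0m^2+O(m).$$
\end{proposition}

\begin{proof}
Let $\xi$ be the class of $\OO(1)$ on the first factor of $\mathcal P$. Then $R_i\sim\xi+F_i$ for $i=1,2$. The direct image of $\xi+F_1+F_2$ on $X$ is the globally generated bundle $\OO(F_2)\oplus\OO(F_1)$, so this class embeds the first factor in $X\times\PP^3$. The same holds for the second factor. Therefore $H_0+(R_1+F_2)+(R_3+F_4)$ is very ample on $Y$. As $F$ is base point free, $L$ is very ample.

Since $K_{\hat X}\sim E+E'\sim mF_1-\hat B_1$, we have
$$K_Y\sim m(F_1-R_1)+(m-1)(R_1+R_2)+(e-1)(R_3+R_4).$$
Here $m$ and $e$ are even, $R_1-R_2\sim F_1-F_2$ and $R_3-R_4\sim F_3-F_4$. So both $K_Y$ and $L$ are congruent to $F$ modulo $2$.

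Put $D=2H_0+3F$. Numerically,
\begin{align*}
K_Y&\equiv\rho^*\Big(\sum_i(m_i-1)F_i-\big(3-\tfrac2m-\tfrac2e\big)E-\big(1-\tfrac2m\big)E'\Big),\\
L&\equiv\rho^*\Big(D-\big(\tfrac2m+\tfrac2e\big)E-\tfrac2mE'\Big).
\end{align*}
As $\deg\rho=me$, we obtain
$$\frac{c_1^2(Y)}{me}=4m^2+16me+4e^2-18e^2-2(m^2-e^2)+O(m),$$
together with $L^2=me(D^2-16)-16e^2$ and $K_Y\cdot L=O(m^2e)$. For $m=e+2$ we find $\alpha_0=D\cdot F-24$ and $\beta_0=D^2-32$. Both are positive because $F^2=24$. Finally, all branch curves are elliptic, so additivity of the Euler number gives
\[c_2(Y)=me(24+2m^2)+8e(m-e)(m-1)(e-1).\qedhere\]
\end{proof}

%---------------------------------------------------------------
\section{General position and centers} \label{centers}

Part (1) of the next lemma is a slight extension of \cite[Prop. 2.1]{KV24}.

\begin{lemma} \label{general}
Let $\pi\colon V\to M$ be a surjective morphism of nonsingular projective varieties, and let $d=\dim V$. Let $Z$ be the intersection of general members of very ample systems $|A_1|,\dots,|A_{d-z}|$, where $z\geq 1$.
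\begin{itemize}
\item[(1)] If $\dim M>2z$ and all fibers of $\pi$ have dimension at most $d-2z$, then $\pi|_Z$ is a closed embedding.
\item[(2)] If $\pi$ is flat, $\dim M=5$, $z\le4$, and each $A_i$ is a sum of five very ample divisors, then $\pi|_Z$ is finite.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The fibers of the projection $V\times_MV\to V$ have dimension at most $d-2z$, with strict inequality over a dense open set. So $\dim V\times_MV\le2d-2z-1$. The locus where $d\pi$ has rank $j$ has image of dimension at most $j$, so it has dimension at most $j+d-2z$. The tangent directions killed by $d\pi$ therefore form a set of dimension at most $(j+d-2z)+(d-j-1)=2d-2z-1$. Containing a given subscheme of length two imposes $2(d-z)$ conditions on the divisors. Hence a general $Z$ contains no such subscheme of a fiber.

(2) Six distinct points impose independent conditions on each $|A_i|$. The sextuples contained in a fiber depend on $5+6(d-5)<6(d-z)$ parameters. So a general $Z$ meets each fiber in at most five points.
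\end{proof}

By the Lefschetz theorem, we may replace the variety $M$ of Theorems \ref{A} and \ref{B} by a general linear section. \textit{From now on $\dim M=5$.} Put $M'=M\times\PP^4$.

\begin{definition}
A \textit{center} is a nonsingular closed subvariety of $M'$ of dimension $3$ or $4$ which is finite over $M$.
\end{definition}

Let $g\colon Z\to M'$ be a morphism from a nonsingular projective variety of dimension $z$. We denote by $\langle Z,g\rangle$ the tuple of homology classes
$$g_*\big(\mu(c(Z))\cap[Z]\big)\in H_*(M',\ZZ),$$
where $\mu$ runs over the monomials in Chern classes of weighted degree at most $z$. When $g$ is an inclusion we write $\langle Z\rangle$.

\begin{proposition} \label{point}
Let $N$ be a nonsingular projective variety of dimension $z\in\{3,4\}$. Then $\langle N,\mathrm{const}\rangle$ is an integral linear combination of tuples $\langle Z\rangle$, where the $Z$ are centers of dimension $z$.
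\end{proposition}

\begin{proof}
By \cite[Thm. 1.6]{KV24}, the Chow group of a nonsingular projective variety is generated by push-forwards of products of divisor classes under flat morphisms from nonsingular projective varieties. Apply this to a point of $M'$. It then suffices to prove the statement for $\deg(D_1\cdots D_s)\,\langle N,\mathrm{const}\rangle$, where $V_0\to M'$ is flat, $V_0$ is nonsingular and projective of dimension $s$, and the $D_i$ are divisors on $V_0$.

Let $V=V_0\times N$, with its flat morphism $f\colon V\to M'$. For divisors $A_1,\dots,A_s$ on $V$, let $\Theta(A_1,\dots,A_s)$ be the tuple of the classes
$$f_*\Big(\mu\Big(\frac{c(V)}{\prod_i(1+A_i)}\Big)A_1\cdots A_s\cap[V]\Big).$$
If each $A_i$ is a sum of five very ample divisors, then by Lemma \ref{general} a general complete intersection embeds in $M'$ and is finite over $M$. In that case $\Theta$ is the tuple of a center. On the other hand, $D_1\cdots D_s$ is a multiple of the class of $\{\mathrm{pt}\}\times N$, on which the $D_i$ and the tangent bundle of $V_0$ are trivial. So
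$$\Theta(D_1,\dots,D_s)=\deg(D_1\cdots D_s)\,\langle N,\mathrm{const}\rangle.$$

Take $A$ so ample that $D_i+jA$ is a sum of five very ample divisors for all $i$ and all $j\ge1$. The function $j\mapsto\Theta(D_1+jA,\dots,D_s+jA)$ is polynomial, so its finite differences of high order vanish. This expresses its value at $0$ as an integral combination of its values at positive integers.
\end{proof}

We apply the proposition to $N=\PP^3$, $\PP^1\times\PP^2$ and $\PP^4$, and we fix the centers $Z_1,\dots,Z_J$ that appear. At least one of them has dimension $4$. We also fix a very ample divisor $H$ on $M'$ such that $K_{M'}+H$ is divisible by $2$ and all the sheaves $\mathcal I_{Z_j}(H)$ are globally generated. These choices depend only on $M$.

%---------------------------------------------------------------
\section{Surfaces in the fivefold and their Chern numbers} \label{ci}

Let $(Y,L)$ be as in \S\ref{covers}. Put
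$$W=M'\times Y,\qquad A=3(H+L),\qquad V=W\times\PP^1.$$
Thus $\dim V=12$. Let $\Phi$ be the class of a fiber of $V\to\PP^1$.

Fix $y_0\in Y$ and integers $n_1,\dots,n_J\ge0$ with sum $\nu$. For each $j$, place $n_j$ copies of $Z_j\times\{y_0\}$ in fibers of $V\to\PP^1$, using $\nu$ distinct fibers in all. Let $V'\to V$ be the blow-up of their union. Write its exceptional divisor as $G=G_3+G_4$, according to the dimension of the center.

The ideal of this union, twisted by $H+L+\nu\Phi$, is globally generated. Indeed, let $l_1,\dots,l_\nu$ be linear forms defining the chosen fibers. As generators we take the sections $s\prod_il_i$ with $s\in H^0(W,H+L)$, and the sections $s\,l\prod_{i\ne i_0}l_i$ with $l$ any linear form and $s$ vanishing on the $i_0$-th copy. The same argument applies to any subset of the copies. So $H+L+\nu\Phi-G$ and $H+L+\nu\Phi-G_4$ are base point free, and $A+t\Phi-G$ is very ample on $V'$ for $t>\nu$.

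Let $k\ge2$ be even, and let $t_1,\dots,t_{10}>\nu$ be integers with even sum $t$. Put
$$A_1=kA+t_1\Phi,\qquad A_i=A+t_i\Phi\quad(2\le i\le10).$$
We define $S\subset V'$ as the intersection of general members of the ten very ample systems $|A_i-G|$. It is a nonsingular connected surface.

\begin{proposition} \label{props}
The projection $S\to M$ is a closed embedding and induces an isomorphism of fundamental groups. The class $K_S$ is ample, and $S$ is spin if and only if $G_4=0$.
\end{proposition}

\begin{proof}
The fibers of $V\to M$ have dimension $7$. Since centers are finite over $M$, a fiber of $G\to M$ is a finite union of projective spaces of dimension $7$ or $8$. So Lemma \ref{general}(1) applies to $V'\to M$ with $z=2$, and $S$ embeds in $M$. The Lefschetz theorem and Proposition \ref{simply} give $\pi_1(S)\simeq\pi_1(V')\simeq\pi_1(M)$.

By adjunction, $K_S$ is the restriction of
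\begin{equation} \label{canonical}
K=K_W+(k+9)A+(t-2)\Phi-2G_3-3G_4.
\end{equation}
As $\dim W=11$, the divisor $K_W+12(H+L)$ is base point free, by Kodaira vanishing and Castelnuovo-Mumford regularity. The class $K$ is the sum of this divisor, of $2(A+(\nu+1)\Phi-G)$, of $H+L+\nu\Phi-G_4$, and of nonnegative multiples of $H+L$ and $\Phi$. So it is ample.

If $G_4=0$, then $K$ is divisible by $2$, because $k$, $t$ and $K_W+A$ are. If $G_4\ne0$, then $K$ has degree $3$ on a line contracted by $G_4\to V$, so $K$ is nonzero in $H^2(V',\ZZ/2)$. This group injects into $H^2(S,\ZZ/2)$ by the Lefschetz theorem, and therefore $w_2(S)\ne0$.
\end{proof}

Let $\Sigma\subset W$ be the surface cut by nine general members of $|A|$. Put $\kappa=K_\Sigma\cdot A$ and $\eta=A^2\cdot\Sigma$, and define
\begin{align*}
v_0&=-(k\kappa+k^2\eta)\,(4,2),\\
v_1&=\cc(\Sigma)+k\kappa\,(4,2)+k^2\eta\,(3,3),\\
v_2&=k\Big(\cc(\Sigma)+(k+1)\kappa\,(2,1)+\eta\,(k^2+2k,\ k^2+k+1)\Big).
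\end{align*}

\begin{proposition} \label{chern}
With $t'=t_2+\dots+t_{10}$, we have
$$\cc(S)=v_0+t_1v_1+t'v_2+\sum_{j=1}^Jn_j\omega_j,$$
where the vectors $\omega_j$ depend only on $Z_j$, $H$ and $k$, and $|\omega_j|=O(k^3)$.

Moreover, there is a constant $C_0$, depending only on $M$, such that every $\omega\in\Lambda$ can be written as $\sum r_j\omega_j$ with integers $|r_j|\le C_0|\omega|$. If $\omega\in\Lsp$, only centers of dimension $3$ are needed.
\end{proposition}

\begin{proof}
Write $p=c_1^2-2c_2=2\,\mathrm{ch}_2$. Then
\begin{equation} \label{two}
\begin{split}
c_1^2(S)&=K^2\prod_i(A_i-G),\\
3\sigma(S)&=\Big(p(V')-\sum_i(A_i-G)^2\Big)\prod_i(A_i-G).
\end{split}
\end{equation}
The class $p(V')-p(V)$ is supported on $G$. We have $\prod A_i=kA^{10}+(t_1+kt')A^9\Phi$. So the terms of \eqref{two} pulled back from $V$ add up, respectively, to
\begin{gather*}
(t_1+kt')\big(c_1^2(\Sigma)+2k\kappa+k^2\eta\big)+2(t-2)(k\kappa+k^2\eta),\\
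(t_1+kt')\big(3\sigma(\Sigma)-k^2\eta\big)-2(kt_1+t')k\eta.
\end{gather*}
In the coordinates $(c_1^2,c_2)$, this is $v_0+t_1v_1+t'v_2$.

The other terms split into contributions of the disjoint components of $G$. To compute one of them, suppose that there is a single center $Z$, of dimension $z$, with normal bundle $\NN$ in $V$. Let $\iota\colon G\to V'$ be the inclusion. The cokernel of the map from $T_{V'}$ to the pull-back of $T_V$ is $\iota_*(\NN/\OO_G(G))$; see \cite[Lemma 15.4]{Ful98}. Grothendieck-Riemann-Roch for $\iota$ gives
$$p(V')=p(V)+(13-z)G^2-2\iota_*c_1(\NN).$$
The class $(-G|_G)^{11-z+i}$ pushes forward to the Segre class $s_i(\NN)$ on $Z$, and $s(\NN)=c(Z)/c(M')$. Classes of positive degree coming from $Y\times\PP^1$ vanish on $Z$. Hence the contribution of $Z$ is the integral over $Z$ of a universal polynomial in $H$, $k$, and the Chern classes of $Z$ and $M'$. It has degree at most $3$ in $k$. In other words, it equals $\Omega_{z,k}(\langle Z\rangle)$ for a linear map $\Omega_{z,k}$ that is independent of $Y$ and of the $t_i$. This defines the $\omega_j$ and proves the first part.

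To evaluate $\Omega_{z,k}$ on $\langle N,\mathrm{const}\rangle$, we set all classes of positive degree coming from $M'$ equal to zero. Then $s_i(\NN)$ becomes $c_i(N)$, and $c_1(\NN)$ becomes $-c_1(N)$. By \eqref{canonical}, the two expressions in \eqref{two} become
\begin{align*}
(z-1)^2G^{12}&=-(z-1)^2c_z(N),\\
\big((3-z)G^2-2\iota_*c_1(\NN)\big)G^{10}&=(z-3)c_z(N)+2c_1(N)c_{z-1}(N).
\end{align*}
These do not depend on $k$, and their values are as follows.
$$\begin{array}{c|cc|c}
N & c_z & c_1c_{z-1} & \text{contribution to }(c_1^2,\sigma)\\ \hline
\PP^3 & 4 & 24 & (-16,16)\\
\PP^1\times\PP^2 & 6 & 24 & (-24,16)\\
\PP^4 & 5 & 50 & (-45,35)
\end{array}$$
In the coordinates $(c_1^2,\sigma)$, the lattice $\Lambda$ consists of the integer pairs with $8\mid c_1^2-\sigma$, and $\Lsp=8\ZZ\times16\ZZ$. So the first two rows form a basis of $\Lsp$. The signature identifies $\Lambda/\Lsp$ with $\ZZ/16$, which is generated by the third row. By the choice of the $Z_j$, each row is an integral combination of the $\omega_j$ with $\dim Z_j=z$, with coefficients depending only on $M$. The second part follows.
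\end{proof}

Finally, we expand powers of $A=3(H+L)$ on $M'\times Y$. With constants depending only on $M$, this gives
\begin{equation} \label{sigma}
\begin{gathered}
\cc(\Sigma)=3^9H^9\,\cc(Y)+O\big(|K_Y\cdot L|+L^2\big),\\
\kappa=10\cdot3^{10}H^9\,(K_Y\cdot L)+O(L^2),\qquad \eta=55\cdot3^{11}H^9\,L^2.
\end{gathered}
\end{equation}

%---------------------------------------------------------------
\section{Geography of spin and non-spin surfaces} \label{geo}

In this section $m=e+2$, so $m$ can be any number of the form $2j^2+2$ with $j\geq1$. All implied constants depend only on $M$. By Proposition \ref{invY} and \eqref{sigma}, there are $h,\alpha,\beta>0$ such that $c_1^2(\Sigma)$, $c_2(\Sigma)$, $\kappa$ and $\eta$ equal
$$3hm^4,\qquad hm^4,\qquad h\alpha m^3,\qquad h\beta m^2,$$
each up to a factor $1+O(1/m)$. For $v=(a,b)$ with $b>0$, put $\theta(v)=a/b-1$. Then
\begin{align*}
\theta(v_1)&=\frac{c_1^2(\Sigma)-c_2(\Sigma)+2\kappa k}{c_2(\Sigma)+2\kappa k+3\eta k^2},\\
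\theta(v_2)&=\frac{(c_1^2(\Sigma)-c_2(\Sigma)+\kappa-\eta)+(\kappa+\eta)k}{(c_2(\Sigma)+\kappa+\eta)+(\kappa+\eta)k+\eta k^2}.
\end{align*}
We compare these with the functions
$$\lambda_1(x)=\frac{2+2\alpha x}{1+2\alpha x+3\beta x^2},\qquad \lambda_2(x)=\frac{2+\alpha x}{1+\alpha x+\beta x^2}.$$
For large $m$, the coefficients of the powers of $k$ above are all positive. So $\theta(v_i)=\lambda_i(k/m)(1+O(1/m))$ uniformly in $k$. Since $\lambda_i'/\lambda_i$ is bounded on $[0,\infty[$, we get
\begin{equation} \label{approx}
\theta(v_i)=\lambda_i(x)\big(1+O(1/m)\big)\qquad\text{whenever } x>0 \text{ and } |k-xm|\le2.
\end{equation}
Both functions take the value $2$ at $x=0$, tend to $0$ at infinity, and lie in $]0,2[$ for $x>0$. They never cross, because
$$\lambda_2(x)-\lambda_1(x)=\frac{\alpha x+4\beta x^2+\alpha\beta x^3}{(1+2\alpha x+3\beta x^2)(1+\alpha x+\beta x^2)}.$$
These formulas show that, for $x>0$,
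\begin{equation} \label{orders}
\lambda_i\asymp\min(1,\tfrac1x),\qquad 2-\lambda_i\asymp\min(x,1),\qquad \lambda_2-\lambda_1\asymp\min(x,\tfrac1x).
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
Let $w=(a,b)$ be as in the statement, with $C$ to be chosen. The implied constants below do not depend on $C$. Put $\delta=\min(\theta(w),2-\theta(w))\in\,]0,1]$. The hypothesis reads
\begin{equation} \label{large}
b\ge C^8\delta^{-8}.
\end{equation}

\textit{Step 1: we place $w$ well inside the cone spanned by $v_1$ and $v_2$.} Choose $x>0$ with $\frac12(\lambda_1(x)+\lambda_2(x))=\theta(w)$. By \eqref{orders},
$$\delta\asymp\min(x,1/x)\asymp\lambda_2(x)-\lambda_1(x).$$
Given a large constant $C_1$, choose $m=2j^2+2$ and an even $k$ with
$$C_1\max(1,1/x)\le m\le4C_1\max(1,1/x),\qquad xm\le k<xm+2.$$
By \eqref{approx} and \eqref{orders}, $|\theta(v_i)-\lambda_i(x)|=O(\delta/C_1)$. We fix $C_1$, depending only on $M$, so that this error is at most $\frac14(\lambda_2(x)-\lambda_1(x))$. Then
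\begin{equation} \label{inside}
\theta(w)-\theta(v_1)\asymp\delta,\qquad \theta(v_2)-\theta(w)\asymp\delta.
\end{equation}
If $x\le1$, we have $k=O(1)$ and $m=O(1/\delta)$. If $x\ge1$, we have $m=O(1)$ and $k=O(1/\delta)$. In both cases
$$|v_0|,\,|v_1|,\,|v_2|=O(\delta^{-4}),\qquad |\omega_j|=O(\delta^{-3}).$$

\textit{Step 2: we find a surface with Chern numbers near $w$.} In the spin case, let $I$ be the set of indices of the centers of dimension $3$. In the non-spin case, let $I=\{1,\dots,J\}$. Let $n_0$ be the least integer greater than $2C_0(|v_1|+|v_2|)$, so that $n_0=O(\delta^{-4})$. Put
$$w'=(a',b')=w-v_0-n_0\sum_{j\in I}\omega_j.$$
By \eqref{large}, $|w'-w|=O(\delta^{-7})=O(C^{-8}\delta b)$. So for large $C$ we have $b'\asymp b$, and \eqref{inside} holds for $w'$ as well.

Write $w'=\tau_1v_1+\tau_2v_2$ with real $\tau_i$, and let $b_i>0$ be the second coordinate of $v_i$. Then
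$$\tau_1b_1=b'\,\frac{\theta(v_2)-\theta(w')}{\theta(v_2)-\theta(v_1)}\asymp b,\qquad \tau_2b_2=b'\,\frac{\theta(w')-\theta(v_1)}{\theta(v_2)-\theta(v_1)}\asymp b.$$
Hence each $\tau_i$ is at least a positive constant times $b\delta^4\ge C^8\delta^{-4}$. We fix $C$ so large that this forces $\tau_i\ge9(2Jn_0+1)$. Take even integers $t_1\in[\tau_1,\tau_1+2[$ and $t'\in[\tau_2,\tau_2+2[$, and split $t'=t_2+\dots+t_{10}$ with all $t_i>2Jn_0$.

Let $S_0$ be the surface of \S\ref{ci} with these $m,k,t_i$, with $n_j=n_0$ for $j\in I$, and with $n_j=0$ otherwise. By Proposition \ref{chern},
$$\omega:=w-\cc(S_0)=(\tau_1-t_1)v_1+(\tau_2-t')v_2,$$
so $|\omega|\le2(|v_1|+|v_2|)$.

\textit{Step 3: we correct the error.} We have $\omega\in\Lambda$. In the spin case $S_0$ is spin by Proposition \ref{props}, so $\omega\in\Lsp$. In either case, Proposition \ref{chern} gives $\omega=\sum_{j\in I}r_j\omega_j$ with integers $|r_j|<n_0$.

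Repeat the construction with $n_j=n_0+r_j$ for $j\in I$, keeping the other parameters. This is allowed, since $0<n_j<2n_0$ and so $\nu<t_i$ for all $i$. The new surface $S$ has $\cc(S)=w$. We have $G_4=0$ in the spin case and $G_4\neq0$ in the non-spin case. Proposition \ref{props} gives all the required properties.
\end{proof}

%---------------------------------------------------------------
\section{Smallest degrees and negative curvature} \label{other}

We now let $m$ and $e$ vary independently, and keep the other parameters bounded.

\begin{proof}[Proof of Theorem \ref{B}]
In \S\ref{ci}, take $k=2$ and $t_1=\dots=t_{10}=2$. Use no center in the spin case, and one center of dimension $4$ in the non-spin case. Proposition \ref{props} applies. By Propositions \ref{invY} and \ref{chern}, and by \eqref{sigma},
$$\cc(S)=38\cdot3^9H^9\,\cc(Y_{m,e})+O(m^2e).$$
If $H_M$ is the hyperplane class of $M$, then $\deg S=H_M^2\prod_i(A_i-G)=O(L^2)=O(me)$.

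The function
$$\lambda(y)=\frac{y^2+8y-6}{y^2+4y-4}$$
is continuous on $[1,\infty[$, has $\lambda(1)=3$, and tends to $1$ at infinity. Choose $y\ge 1$ with $\lambda(y)=r$, taking $y=1$ if $r=3$. Let $e=n^2/2\to\infty$, and let $m$ be the least even integer greater than $ye$. By Proposition \ref{invY}, the slope of $S$ tends to $r$, while $c_2(S)\asymp e^4$ and $\deg S=O(e^2)$. If $r=3$, then $m=e+2$ and $3c_2(S)-c_1^2(S)=O(e^3)$.

Conversely, let $S$ be any nonsingular surface of general type in a projective space, with hyperplane class $H_S$ and degree $d$. The double point formula for a general projection to $\PP^4$ \cite[\S9.3]{Ful98} gives
$$d^2-10d-5K_S\cdot H_S-c_1^2(S)+c_2(S)\ge0.$$
Since $K_S\cdot H_S>0$, we get $d^2\ge c_1^2-c_2$. Along a sequence with limit slope $r>1$, the right side is $(r-1+o(1))c_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Mohsen \cite{Moh22} proves that a projective manifold of dimension at least $4d-1$, with a given K\"ahler metric, contains nonsingular $d$-dimensional complete intersections of ample divisors on which the induced metric has negative holomorphic bisectional curvature. Apply this with $d=5$ to $M_0\times\PP^{19}$, where $\pi_1(M_0)\simeq\Pi$. The resulting fivefold $M$ has $\pi_1(M)\simeq\Pi$ by the Lefschetz theorem. Bisectional curvature does not increase on complex submanifolds, so Theorem \ref{A} for $M$ gives the result.
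\end{proof}

We end with the limits of Theorem \ref{A}.

\begin{proposition} \label{limits}
\begin{itemize}
\item[(1)] Suppose that $M$ has ample cotangent bundle. There is $c>0$ such that every nonsingular surface $S\subset M$ satisfies $c_1^2(S)\ge c_2(S)+c\cdot c_2(S)^{2/3}$.
\item[(2)] If $S$ is a nonsingular surface in a very general principally polarized abelian fourfold, then $c_1^2(S)-c_2(S)$ is $6$ times a square. So Theorem \ref{A} fails in dimension $4$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Embed $M$ in a projective space. Let $H_S$ be the hyperplane class of $S$, and put $d=H_S^2$. There is a rational $\epsilon>0$ such that the $\QQ$-twist of $\Omega^1_M$ by $-\epsilon$ times the hyperplane class is nef. Its quotient $\Omega^1_S\langle-\epsilon H_S\rangle$ is then nef. So $(K_S-2\epsilon H_S)\cdot H_S\ge0$, and the Segre number $c_1^2-c_2$ of this twist is nonnegative. Together these give
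$$c_1^2(S)-c_2(S)\ \ge\ 3\epsilon K_S\cdot H_S-3\epsilon^2d\ \ge\ \tfrac32\epsilon\,K_S\cdot H_S\ >\ 0.$$
A hyperplane section has genus at most $\binom{d-1}2$, so $K_S\cdot H_S\le d^2$. By the Hodge index theorem,
$$c_2(S)<c_1^2(S)\le(K_S\cdot H_S)^2/d\le(K_S\cdot H_S)^{3/2}.$$
Thus we may take $c=\frac32\epsilon$.

(2) Let $\vartheta$ be the polarization. By Mattuck's theorem \cite{Mat58}, the class of $S$ is a rational multiple of the primitive integral class $\vartheta^2/2$, so it equals $j\vartheta^2/2$ with $j\in\ZZ$. The normal bundle of $S$ has total Chern class $c(S)^{-1}$. The self-intersection formula then gives $c_1^2(S)-c_2(S)=j^2\vartheta^4/4=6j^2$.
\end{proof}

\begin{remark}
By (1), the best exponent in the left inequality of Theorem \ref{A} lies between $2/3$ and $7/8$. On the right, Theorem \ref{B} reaches the exponent $3/4$ along a sequence. We do not know whether all pairs up to that order occur in every $M$, nor whether some $M$ forbids a closer approach to the Bogomolov-Miyaoka-Yau line.
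\end{remark}

%---------------------------------------------------------------
\end{document}
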